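\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sm}{{\rm sm}}
\newcommand{\hvol}{\widehat{\rm vol}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{que}{Question}

\begin{document}
\title{Boundedness of second homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the smooth loci of klt singularities of a given dimension, with local volume bounded away from zero, have finitely many homotopy 2-types. In particular their local class groups and topological Brauer groups are bounded. The same statement for 3-types is false.
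\end{abstract}

\tableofcontents

\bigskip
\noindent{\bf MSC class}: 14B05, 14J17, 32S50.

\section{Introduction}

All varieties are complex. For a normal singularity $x\in X$, let $U(x,X)$ be the smooth locus of the intersection of $X$ with a small ball around $x$. If $x$ is an isolated singular point, this space is homotopy equivalent to the link. Its topology in low degrees has algebraic meaning. The group $\pi_1$ classifies quasi-\'etale covers, $H^2$ contains the local class group when the singularity is rational, and the torsion of $H^3$ is the topological Brauer group. All three are determined by the {\it homotopy 2-type}, which consists of $\pi_1$, the $\pi_1$-module $\pi_2$ and the Postnikov class in $H^3(\pi_1,\pi_2)$.

For an $n$-dimensional klt singularity $x\in(X,\Delta)$, the fundamental group is well understood. Xu proved that the algebraic local fundamental group is finite \cite{Xu14}, and Braun that $\pi_1(U(x,X))$ is finite \cite{Bra21}. Xu and Zhuang bounded its order by $n^n/\hvol(x,X,\Delta)$, where $\hvol$ is the local volume of Li (cf. \cite{Li18,XZ21}). They later showed that singularities of volume at least $\epsilon$ degenerate to a bounded family of cones, which bounds their multiplicity and embedding dimension \cite{XZ24}.

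The singularities themselves do not form a bounded family, even topologically. The fourfolds
$$x_1^2+x_2^2+x_3^2+x_4^2+x_5^m=0$$
all degenerate to the same klt quadric, so their volumes are bounded away from zero (cf. \cite{BL21}). Yet $\pi_3$ of the link has order $m$ (cf. \cite[\S\S8--9]{Mil68}). This leaves one homotopy group undecided.

\begin{que}
Does a lower bound on the local volume bound $\pi_2(U(x,X))$?
\end{que}

We know of no earlier bound of this kind, even for the rank. The closest results we are aware of are the bound on the number of generators of the torsion of the local class group in \cite{BFMS22}, and Koll\'ar's description of the torsion in $H_2$ for links of isolated quasi-homogeneous threefold singularities of klt type \cite{Kol05}. Our main theorem answers the question in every dimension.

\begin{thm}\label{t-local}
Fix $n\in\mathbb N$, $\epsilon>0$ and a finite set $I\subset[0,1]\cap\Q$. Let $x\in(X,\Delta)$ range over the $n$-dimensional algebraic klt singularities with coefficients in $I$ and $\hvol(x,X,\Delta)\ge\epsilon$. Then the spaces $U(x,X)$ have finitely many homotopy 2-types.
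\end{thm}

\begin{cor}\label{c-main}
In the setting of Theorem \ref{t-local}, there are finitely many possibilities for
\begin{enumerate}
\item the algebraic and the analytic local class group of $x\in X$,
\item the topological Brauer group $H^3(U(x,X),\Z)_{\rm tors}$, and
\item if $n=3$ and the singularity is isolated, the diffeomorphism type of the universal cover of the link.
\end{enumerate}
\end{cor}

By the example above and its products with affine spaces, Theorem \ref{t-local} cannot be extended to 3-types for any $n\ge4$. Nor can the volume be replaced by the order of $\pi_1$ and the multiplicity. Indeed, the links of the klt threefolds $xy=z^m+w^m$ and $x^3+y^3+z^3=w^m$ are simply connected. For the first, $\pi_2$ has rank $m-1$. For the second, $\pi_2$ has order $m^2$ when $3\nmid m$.

Theorem \ref{t-local} comes from a statement about deformations. For a flat analytic germ $(\cX,y)\to(\C,0)$, the {\it Milnor fiber} is the intersection of a small ball around $y$ with a nearby fiber $X_s$. It may be singular.

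\begin{thm}\label{t-def}
Let $y\in Y$ range over a bounded set of rational singularities of dimension $n\ge3$, and let $M$ range over the Milnor fibers of all their one-parameter deformations. Then the groups $H_2(M^{\sm},\Z)$ fall into finitely many isomorphism classes.
\end{thm}

For one isolated singularity, this follows from the existence of a finite-dimensional versal deformation. The content of the theorem is the non-isolated case, where a single $Y$ can have infinitely many Milnor fibers. For example, the smoothing $xy+z^2=s(w^m-s)$ has $b_3=m-1$. The families $x^3+y^3+z^3=sw^m$ show that the theorem fails for log canonical singularities.

To prove Theorem \ref{t-def}, we fiber $M$ in surfaces and compare $H_2(M^{\sm})$ with the coinvariants of the monodromy. The discriminant of this fibration is unbounded. However, the part over which the surfaces have non-rational singularities has bounded multiplicity, and elsewhere the local monodromy preserves a Euclidean norm. From this we deduce that the monodromy group is generated by elements of bounded norm. Controlling a monodromy group by the size of its generators is a technique of Deligne \cite{Del87}. The Weierstrass division in our argument is similar to the one in \cite{Dri02}. Theorem \ref{t-local} then follows by degenerating along a Koll\'ar component. Our bounds are not effective.

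\section{Boundedness of second homotopy groups}

\noindent{\bf Notation and Convention:} Homology and cohomology have integer coefficients unless stated otherwise. A set of finitely generated abelian groups is {\it bounded} if it contains finitely many isomorphism classes, that is, if the ranks and the orders of the torsion subgroups are bounded. This property passes to subgroups, and to extensions by finite groups of bounded order. A set of singularities is {\it bounded} if there is a flat morphism $\cY\to B$ of schemes of finite type over $\C$, with a section, such that each member is the germ of a fiber at its marked point.

A deformation is {\it versal} if it induces every deformation, by a classifying map which can be chosen to extend a given one on a closed subgerm of the base (cf. \cite[II.1]{GLS07}). We refer to \cite{BCR98} for semialgebraic geometry and to \cite{GM88} for stratifications.

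\vspace{6mm}

By a {\it versal family of surfaces} we mean a flat morphism $\pi:\cS\to D$ of affine schemes of finite type such that
\begin{enumerate}
\item the fibers $\cS_d$ are normal surfaces,
\item the non-smooth locus $\Xi$ of $\pi$ is finite over $D$, and
\item at each closed point $p\in\cS$, the germ of $\pi$ is a versal deformation of the germ of its fiber.
\end{enumerate}
Let $Z\subset D$ be the set of $d$ such that $\cS_d$ has a non-rational singularity. It is closed, by (2) and the openness of rationality \cite{Elk78}. We denote its ideal by $I_Z$.

Fix closed embeddings $D\subset\C^a$ and $\cS\subset D\times\C^b$. Let $\Omega$ be the set of triples $\omega=(d,p,\rho)\in D\times\C^b\times\R_{>0}$ such that the sphere with center $p$ and radius $\rho$ avoids the singular points of $\cS_d$ and is transverse to $\cS_d$. It is an open semialgebraic subset. Put
$$F_\omega=\{y\in\cS_d : |y-p|\le\rho\},\qquad \Omega^*=\{(d,p,\rho)\in\Omega : d\notin Z\}.$$

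By Noetherian induction, we partition $D$ into finitely many smooth locally closed subvarieties $\Sigma$ with the following property. Over $\Sigma$, the reduced preimage in $\Xi$ is \'etale, and together with its complement it forms a Whitney stratification of $\pi^{-1}(\Sigma)$. By Thom's first isotopy lemma, the spaces $F_\omega$ form a fiber bundle over $\Omega_\Sigma=\{(d,p,\rho)\in\Omega:d\in\Sigma\}$. So the groups $H^2(F_\omega)$ form a local system $\cH$ on each $\Omega_\Sigma$.

\begin{lem}\label{l-norm}
There is a finite cover of $\Omega^*$ by open semialgebraic subsets $O_\sigma$ such that $\cH\otimes\R$ has a parallel Euclidean norm on $O_\sigma\cap\Omega_\Sigma$, for all $\sigma$ and $\Sigma$.
\end{lem}

\begin{proof}
First note that the points with smooth fiber are dense in $D\setminus Z$. Otherwise $\Xi$ would dominate an irreducible component of $D\setminus Z$. Over a general point of this component we would find a singular point which persists in all nearby fibers. By versality it would not be smoothable. But rational surface singularities are smoothable, along the Artin component (cf. \cite{Art74b}).

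Next we construct the norm near a point $\omega=(d,p,\rho)\in\Omega^*$. Choose disjoint small Milnor balls around the singular points $p_i$ of $F_\omega$. For $\omega'$ in a small neighborhood $O\subset\Omega^*$ of $\omega$, these balls cut $F_{\omega'}$ into inner pieces $F_i$ and an outer piece $F^\circ$. The outer pieces form a topologically trivial family over $O$. The boundary of $F_i$ is diffeomorphic to the link of the rational singularity $p_i$, which is a rational homology sphere. So Mayer--Vietoris gives a splitting of local systems on $O\cap\Omega_\Sigma$,
$$H^2(F_{\omega'},\R)=H^2(F^\circ,\R)\oplus\bigoplus_iH^2(F_i,\R),$$
in which the first summand is constant.

The intersection form on $H^2(F_i,\R)=H^2(F_i,\partial F_i;\R)$ is parallel, and we claim it is negative definite. If $F_i$ is smooth, it is the Milnor fiber of a smoothing of $p_i$. The claim then follows from the formula $\mu_0+\mu_+=2p_g$ of Durfee and Steenbrink (cf. \cite{Ste83}), as $p_g=0$. In general, remove from $F_i$ small cones around its singular points, which are rational. The remaining manifold has the same real intersection form. This form is non-degenerate, since all boundary components are rational homology spheres. By the first paragraph, this manifold embeds in a nearby smooth inner piece, which proves the claim. Thus $\cH\otimes\R$ has a parallel Euclidean norm on $O\cap\Omega_\Sigma$.

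Finally, identify $\Omega^*$ semialgebraically with a union of open simplices of a finite simplicial complex, compatibly with all the $\Omega_\Sigma$. For such a simplex $\sigma$, let $O_\sigma$ be its open star in $\Omega^*$, and pick $\omega\in\sigma$. The homotheties with center $\omega$ and ratio in $(0,1]$ map each open simplex of $O_\sigma$ into itself. For a small ratio they map $O_\sigma$ into the neighborhood $O$ found above. Hence the local system on $O_\sigma\cap\Omega_\Sigma$ is isomorphic to a pull back of the one on $O\cap\Omega_\Sigma$, and it inherits a parallel norm.
\end{proof}

Let $k\ge1$. Given a holomorphic germ $\Psi:(\C^k\times\C,0)\to(D,d)$, a triple $(d,p,\rho)\in\Omega$ and a small open polydisc $0\in T\subset\C^k$, we put
$$\cN_s=\{(t,y):t\in T,\ y\in F_{(\Psi(t,s),p,\rho)}\}$$
for small $s\in\C$. The next proposition is the main step. It makes no assumption on how $\Psi$ meets the discriminant $\pi(\Xi)$ outside $Z$.

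\begin{prop}\label{p-mon}
Fix a versal family of surfaces and an integer $e$. There is a bounded set $\mathcal A$ of abelian groups with the following property. Let $\Psi$ and $(d,p,\rho)$ be as above, and assume that the pull back of $I_Z$ to $\C^k\times\{0\}$ has order at most $e$ at the origin. Then, in suitable linear coordinates on $\C^k$, there are arbitrarily small polydiscs $T$ such that
$$H_c^{2k+2}(\cN_s)\in\mathcal A\qquad\text{for all sufficiently small } s\ne0.$$
\end{prop}

\begin{proof}
We call a constant {\it uniform} if it depends only on the family and on $e$.

\medskip
\noindent{\it Step 1: uniform constants.} Fix the cover and the norms of Lemma \ref{l-norm}. Each of the sets $O_\sigma\cap O_{\sigma'}\cap\Omega_\Sigma$ has finitely many path components. So the stalks of $\cH$, equipped with one of these norms, fall into finitely many isomorphism classes. For the same reason, there is a uniform $C$ such that any two of these norms on a stalk differ by a factor of at most $C$.

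On the Euclidean space $\mathbb E=\C^a\times\C^b\times\R$ define
$$r_\sigma=\min\{1,{\rm dist}(\,\cdot\,,\Omega^*\setminus O_\sigma)\},\qquad r=\max_\sigma r_\sigma.$$
These functions are semialgebraic and 1-Lipschitz. A point $\omega\in\Omega^*$ lies in $O_\sigma$ if and only if $r_\sigma(\omega)>0$. In particular $r>0$ on $\Omega^*$.

Fix finitely many polynomials generating $I_Z$. By assumption, for one of them, say $q$, the function $q(\Psi(t,0))$ has order at most $e$. Let $D_0$ be the intersection of $D$ with a closed ball around $d$, so small that $D_0\times\{(p,\rho)\}\subset\Omega$. From now on we identify $\C^a$ with $\C^a\times\{(p,\rho)\}\subset\mathbb E$. We claim that
\begin{equation}\label{e-loj}
r\ge c\,|q|^K\quad\text{on }D_0,
\end{equation}
with a uniform integer $K$ and a constant $c>0$ which need not be uniform. Indeed,
$$\varphi(\tau)=\min\{r(d'):d'\in D_0,\ |q(d')|\ge\tau\}$$
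is a positive, non-decreasing semialgebraic function of $\tau>0$, wherever it is defined. As $(d,p,\rho)$ and the radius of $D_0$ vary, it stays in one semialgebraic family. So its graph lies on a plane curve of uniformly bounded degree. This bounds the leading exponent of its Puiseux expansion at $0$, which gives \eqref{e-loj}.

Let $\gamma:[0,1]\to\mathbb E$ be a polynomial path of degree at most $eK$. The closed sets $\{r_\sigma\circ\gamma=r\circ\gamma\}$ cover $[0,1]$, and they vary in a semialgebraic family with the coefficients of $\gamma$. Hence there is a uniform $\ell$ such that $[0,1]$ can be cut into at most $\ell$ closed intervals, each contained in one of these sets.

\medskip
\noindent{\it Step 2: approximation by polynomials.} Let $\Sigma$ be the stratum containing the generic point of the Zariski closure of the image of $\Psi$. There is a nonzero holomorphic germ $h$ such that $\Psi$ maps $\{h\ne0\}$ into $\Sigma\setminus\{q=0\}$. Write $h=s^jg$, where $g$ is not divisible by $s$. Choose linear coordinates $t=(z,u)\in\C\times\C^{k-1}$ such that $g(z,0,0)\not\equiv0$ and $q(\Psi(z,0,0))$ has order at most $e$.

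By the Weierstrass preparation theorem, $q\circ\Psi$ is a unit times a Weierstrass polynomial $P$ in $z$ of degree at most $e$. Dividing the coordinates of $\Psi$ by $zP^K$, we obtain
$$\Psi=\Phi+zP^K\Theta,$$
where $\Phi$ and $\Theta$ are holomorphic maps to $\C^a$, and $\Phi$ is a polynomial in $z$ of degree at most $eK$. The map $\Phi$ need not take values in $D$. By \eqref{e-loj}, $|\Psi-\Phi|$ is at most a constant times $|z|\,r(\Psi)$. So near the origin
\begin{equation}\label{e-close}
|\Psi-\Phi|\le\tfrac14\,r(\Psi).
\end{equation}

Take $T=\{|z|<\delta\}\times T'$. We choose first $\delta$, then $T'$, then $s\ne0$ small, so that $\Psi(T\times\{s\})\subset D_0$, the estimate \eqref{e-close} holds on $T\times\{s\}$, and $g(z,u,s)\ne0$ for $\delta/2\le|z|\le\delta$ and $u\in T'$. Put
$$T^\circ=\{t\in T:g(t,s)\ne0\}.$$

Consider a straight segment in $T^\circ$ along which $u$ is constant. Its image under $\Phi(\cdot,s)$ is a polynomial path of degree at most $eK$. So we can cut the segment into at most $\ell$ pieces, on each of which $r_\sigma(\Phi)=r(\Phi)$ for a single $\sigma$. On such a piece, \eqref{e-close} and the Lipschitz property give
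$$r_\sigma(\Psi)\ \ge\ r(\Phi)-\tfrac14r(\Psi)\ \ge\ \tfrac12r(\Psi)\ >\ 0.$$
Therefore $\Psi(\cdot,s)$ maps the piece into $O_\sigma\cap\Omega_\Sigma$.

\medskip
\noindent{\it Step 3: the monodromy group.} Over the complement of a hypersurface in $T'$, the projection $T^\circ\to T'$ is a fiber bundle whose fibers are discs with finitely many punctures. The fundamental group of this bundle surjects onto $\pi_1(T^\circ)$. The bundle has the section $z=\delta/2$, which extends over the contractible set $T'$. Thus $\pi_1(T^\circ)$ is generated by loops in one general fiber. Every loop in a punctured disc is homotopic to a product of boundaries of triangles with a vertex at the base point.

Let $V$ be the stalk of $\Psi(\cdot,s)^*\cH$ at the base point, equipped with one of our norms, and let $\Gamma\subset{\rm Aut}(V)$ be the monodromy group on $T^\circ$. By Step 2, the boundary of a triangle consists of at most $3\ell$ pieces, along each of which one of the norms is parallel. Its monodromy therefore has operator norm at most $C^{3\ell+1}$ on $V\otimes\R$.

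Only finitely many automorphisms of $V$ satisfy this bound, and $\Gamma$ is generated by some of them. There are also finitely many possibilities for the normed group $V$. Hence the groups of coinvariants $V_\Gamma$ lie in a bounded set $\mathcal A$ which depends only on the family and on $e$.

\medskip
\noindent{\it Step 4: cohomology.} The projection $f:\cN_s\to T$ is proper. Each fiber is homotopy equivalent to its interior, which is a Stein space of dimension two. So $R^if_*\Z=0$ for $i\ge3$ (cf. \cite{Ham83}). Moreover $T$ has real dimension $2k$, and $T\setminus T^\circ$ has real dimension at most $2k-2$. The Leray spectral sequence and Poincar\'e duality now give
$$H_c^{2k+2}(\cN_s)=H_c^{2k}(T,R^2f_*\Z)=H_c^{2k}(T^\circ,R^2f_*\Z)=V_\Gamma.\qedhere$$
\end{proof}

We now cut the singularities of a bounded set down to surfaces. The second part of the next lemma applies Mumford's computation to a surface section, as is done for loops in \cite{Xu14}.

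\begin{lem}\label{l-slice}
Given a bounded set of rational singularities of dimension $n=k+2\ge3$, there are a versal family of surfaces $\pi:\cS\to D$ and integers $e,m$ with the following property. Every member $y\in Y$ has a flat morphism $\lambda:(Y,y)\to(\C^k,0)$, with central fiber $S$, such that
\begin{enumerate}
\item $\lambda$ is induced from the germ of $\pi$ at some point by a map $\psi:(\C^k,0)\to D$, and $\psi^*I_Z$ has order at most $e$ at the origin;
\item for every sufficiently small ball $\mathbb B$ around $y$, the image of
$$H_2(\mathbb B\cap S\setminus\{y\})\to H_2(\mathbb B\cap Y^{\sm})$$
has at most $m$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Elk78}, and after passing to finitely many affine open sets, we may assume that the family is $\cY\subset\mathbb A^N\times B$, that the marked point is the origin, and that all fibers $Y_\beta$ are $n$-dimensional with rational singularities. In particular they are normal and Cohen--Macaulay.

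For a general linear map $\lambda:\mathbb A^N\to\mathbb A^k$, the scheme $S=Y_\beta\cap\lambda^{-1}(0)$ is a Cohen--Macaulay surface with isolated singularities, hence is normal. The pairs $(\beta,\lambda)$ for which $S$ is a normal surface at the origin form a constructible set. Replacing $B$ by a stratification of this set, we obtain a morphism $\cY\to B\times\mathbb A^k$ which, near the marked section, is flat with normal surfaces as fibers.

(1) Fix $\beta_0\in B$, and let $(S_0,0)$ be the corresponding surface singularity. It has an algebraic versal deformation $\pi:(\cS,p_0)\to(D,d_0)$, which \'etale locally induces every algebraic deformation \cite[\S IV]{Elk73}. Formal versality is a Zariski open condition \cite[\S4]{Art74a}, and it implies versality in the analytic category \cite{Fle81}. After an \'etale base change and shrinking, the quasi-finite scheme $\Xi$ becomes finite over $D$, with no point other than $p_0$ above $d_0$. So we may assume that $\pi$ is a versal family of surfaces.

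Thus there are an \'etale neighborhood $W$ of $(\beta_0,0)$ in $B\times\mathbb A^k$, a morphism $\psi:W\to D$, and a common \'etale neighborhood $\mathcal V$, over $W$, of the marked points of
$$\cY\times_{B\times\mathbb A^k}W\qquad\text{and}\qquad\cS\times_DW.$$
Let $W_0\subset W$ be the preimage of $B\times\{0\}$. After shrinking $W$, the image of $\mathcal V$ in the first scheme contains the marked section over $W_0$. Since $\Xi$ is finite over $D$, we can also arrange that its image in the second scheme contains $\Xi\times_DW$.

Let $w\in W_0$ lie over $\beta\in B$, and let $\psi_w$ be the germ at $w$ of the restriction of $\psi$ to the fiber of $W\to B$. Then $\psi_w$ induces $(Y_\beta,0)\to(\C^k,0)$. A general fiber of $Y_\beta\to\mathbb A^k$ has rational singularities. Every singular point of the corresponding fiber of $\pi$ is \'etale locally isomorphic to one of these. Therefore $\psi_w^*I_Z\ne0$. The order of this ideal is an upper semicontinuous function of $w\in W_0$, so it is bounded.

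The image of $W_0$ is a Zariski open neighborhood of $\beta_0$. Finitely many such neighborhoods cover $B$, and we take the disjoint union of the corresponding versal families.

(2) Note that $Y$ is smooth at the smooth points of $S$, so the map is defined. By Hardt's theorem, the pairs $(\mathbb B\cap Y^{\sm},\,\mathbb B\cap S\setminus\{y\})$ have finitely many homeomorphism types. It is thus enough to show that the image is finite, or equivalently that
\begin{equation}\label{e-res}
H^2(\mathbb B\cap Y^{\sm},\Q)\to H^2(\mathbb B\cap S\setminus\{y\},\Q)
\end{equation}
is zero.

Links of rational surface singularities are rational homology spheres. Hence $Y$ is a rational homology manifold outside a closed subset of codimension at least three. By Deligne's construction of the intersection complex, it follows that
$$IH^2(\mathbb B\cap Y,\Q)=H^2(\mathbb B\cap Y^{\sm},\Q).$$
Let $\nu:\tilde Y\to Y$ be a resolution which is an isomorphism over $Y^{\sm}$. By the decomposition theorem \cite{BBD82}, every class in $H^2(\mathbb B\cap Y^{\sm},\Q)$ extends to $\nu^{-1}(\mathbb B\cap Y)$. Its image under \eqref{e-res} then extends to a resolution $\tilde S$ of $\mathbb B\cap S$ which maps to $\tilde Y$. By Mumford \cite{Mum61}, the intersection matrix of the exceptional curves of $\tilde S$ is negative definite. So their classes span $H^2(\tilde S,\Q)$, and these classes vanish on $\mathbb B\cap S\setminus\{y\}$.
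\end{proof}

\begin{proof}[Proof of Theorem \ref{t-def}]
We use the notation of Lemma \ref{l-slice}. Let $s:(\cX,y)\to(\C,0)$ be a deformation of $(Y,y)$. Extend $\lambda$ to a holomorphic map $\Lambda$ on $\cX$. Then
$$(\Lambda,s):(\cX,y)\to(\C^k\times\C,0)$$
is flat, so it is a deformation of $(S,y)$. By versality, it is induced from the germ of $\pi$ at a point $p\in\cS_d$ by a map $\Psi$ with $\Psi(\cdot,0)=\psi$.

Choose a small Milnor radius $\rho$ for $(\cS_d,p)$, and let $L$ be the corresponding link. Choose $T$ as in Proposition \ref{p-mon}. The union $\cN$ of the sets $\cN_s$, for small $s$, is a neighborhood of $y$ in $\cX$, and we can make it arbitrarily small.

The smooth locus $\cN_s^{\sm}$ is an oriented manifold with boundary, of real dimension $2k+4$. Its boundary is diffeomorphic to $L\times T$. The singular locus of $\cN_s$ is finite over $T$, so it has real dimension at most $2k$. By Lefschetz duality,
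$$H_2(\cN_s^{\sm},\partial\cN_s)=H_c^{2k+2}(\cN_s^{\sm})=H_c^{2k+2}(\cN_s).$$
We obtain an exact sequence
\begin{equation}\label{e-seq}
H_2(L)\xrightarrow{\ \iota_s\ }H_2(\cN_s^{\sm})\longrightarrow H_c^{2k+2}(\cN_s).
\end{equation}

Inside $S\setminus\{y\}$, the link $L$ can be pushed into any neighborhood of $y$. So by Lemma \ref{l-slice}(2), the kernel of $\iota_0$ has index at most $m$. A finite set of generators of this kernel bounds 3-chains in a compact subset of $\cN_0^{\sm}$. Near this compact set, $s$ is a submersion both on $\cN$ and on its boundary. The chains can therefore be transported to $\cN_s^{\sm}$ for small $s$, and $\ker\iota_0\subset\ker\iota_s$.

Thus the image of $\iota_s$ has at most $m$ elements. By \eqref{e-seq} and Proposition \ref{p-mon}, for small $s\ne0$ the group $H_2(\cN_s^{\sm})$ belongs to a bounded set which is independent of $Y$ and $\cX$.

Finally, we may arrange that $\mathbb B'\cap\cX\subset\cN\subset\mathbb B\cap\cX$ for two Milnor balls $\mathbb B'$ and $\mathbb B$. For small $s\ne0$, the composite
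$$\mathbb B'\cap X_s^{\sm}\ \subset\ \cN_s^{\sm}\ \subset\ \mathbb B\cap X_s^{\sm}$$
is a homotopy equivalence, by the isotopy lemma. Hence $H_2(M^{\sm})$ is a direct summand of $H_2(\cN_s^{\sm})$.
\end{proof}

Recall that a {\bf Koll\'ar component} of a klt singularity $x\in(X,\Delta)$ is a prime divisor $E$ over $x$ which is the exceptional locus of a projective birational morphism $f:X'\to X$, such that $(X',f_*^{-1}\Delta+E)$ is plt and $-E$ is $f$-ample (cf. \cite{Xu14}). A suitable one lets us regard a neighborhood of $x$ as a Milnor fiber.

\begin{lem}\label{l-deg}
In the setting of Theorem \ref{t-local} with $n\ge3$, the groups $H_2(U(x,X))$ form a bounded set.
\end{lem}

\begin{proof}
Write $X={\rm Spec}\,R$, and let $v$ minimize the normalized volume. By the stable degeneration theorem \cite{XZ25}, $Y={\rm Spec}({\rm gr}_vR)$ underlies a K-semistable log Fano cone with the same volume as $x\in(X,\Delta)$. The coefficients of its boundary are sums of elements of $I$ and are less than one, so they lie in a fixed finite set. By \cite[Theorem 1.1]{XZ24}, K-semistable log Fano cones of dimension $n$, with coefficients in a fixed finite set and volume at least $\epsilon$, form a bounded set. Being klt, they have rational singularities.

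Approximating $v$ by divisorial valuations, we find a Koll\'ar component $E$ with ${\rm gr}_ER\cong{\rm gr}_vR$, compatibly with the vertices (cf. \cite{LX18}). Put $\mathfrak a_j=\{f\in R:{\rm ord}_Ef\ge j\}$ and
$$\cX={\rm Spec}\bigoplus_{j\in\Z}\mathfrak a_js^{-j}.$$
This is flat over ${\rm Spec}\,\C[s]$, with central fiber $Y$. The algebra is generated by $s$ and finitely many elements $x_is^{-w_i}$ with $w_i>0$. In the resulting embedding $\cX\subset\C^N\times\C$, we have $X_1=X$, and both $x$ and the vertex of $Y$ are the origin of $\C^N$. For $s\ne0$, the map $(y_i)\mapsto(s^{w_i}y_i)$ is an isomorphism from $X_s$ to $X$.

This isomorphism identifies the Milnor fiber $M\subset X_s$ with a neighborhood of $x$ in $X$, whose diameter tends to $0$ with $s$. So for small $s$, it lies between two small balls around $x$. The inclusion between the smooth loci of these two balls is a homotopy equivalence. Therefore $H_2(U(x,X))$ is a direct summand of $H_2(M^{\sm})$, and Theorem \ref{t-def} applies.
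\end{proof}

\begin{proof}[Proof of Theorem \ref{t-local}]
Put $U=U(x,X)$ and $G=\pi_1(U)$. By \cite{Bra21} and \cite[Corollary 1.4]{XZ21}, we have $|G|\le n^n/\epsilon$. If $n\le2$, then $x\in X$ is a quotient singularity and $\pi_2(U)=0$.

Assume $n\ge3$. After replacing $X$ by an \'etale neighborhood of $x$, the universal cover $\tilde U\to U$ is induced by a finite Galois morphism $(\tilde X,\tilde x)\to(X,x)$ which is \'etale in codimension one. Let $\tilde\Delta$ be the pull back of $\Delta$. The pair $(\tilde X,\tilde\Delta)$ is klt with coefficients in $I$. By \cite[Theorem 1.3]{XZ21},
$$\hvol(\tilde x,\tilde X,\tilde\Delta)=|G|\cdot\hvol(x,X,\Delta)\ge\epsilon.$$
The space $\tilde U$ is obtained from the smooth locus of a conical neighborhood of $\tilde x$ by removing an analytic subset of real codimension at least four. By the Hurewicz theorem,
$$\pi_2(U)=H_2(\tilde U)=H_2(U(\tilde x,\tilde X)).$$
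So the groups $\pi_2(U)$ form a bounded set by Lemma \ref{l-deg}.

By the Jordan--Zassenhaus theorem, a finite group has finitely many actions, up to isomorphism, on a given finitely generated abelian group. For each action, the group $H^3(G,\pi_2(U))$ is finite. Hence there are finitely many 2-types.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
The 2-type of $U$ determines $H_1(U)$ and $H_2(U)$, and so it determines $H^2(U)$ and $H^3(U)_{\rm tors}$. This gives (2).

For (1), let $X'$ be a resolution of a small Stein neighborhood of $x$ which is an isomorphism over $U$. Since the singularities are rational, the exponential sequence gives ${\rm Pic}(X')=H^2(X')$. The kernel of $H^2(X')\to H^2(U)$ is generated by the exceptional divisors. Thus a Weil divisor whose class in $H^2(U)$ vanishes is principal. So the analytic local class group embeds in $H^2(U)$, and the algebraic one is a subgroup of it.

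For (3), the universal cover of the link is a closed simply connected 5-manifold whose second homology group is $\pi_2(U)$. By Barden's classification \cite{Bar65}, only finitely many such manifolds have a given second homology group.
\end{proof}

\end{document}
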